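# Stable division rings are commutative

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every division ring with a stable theory is commutative. In particular, every stable field has trivial Brauer group and projective absolute Galois group. We also prove that every rosy division ring, hence every division ring with a simple theory, has finite dimension over its centre. Finally, every noncommutative superrosy division ring is a quaternion algebra over a formally real field.

## 1. Introduction

A basic question of model-theoretic algebra is whether a stable division ring must be a field. As Milliet explains in [Mi1], it has two parts. One must show that the ring is *centrally finite*, that is, finite-dimensional over its centre. One must then show that the centre has trivial Brauer group.

### Previous results

Superstable division rings are commutative, by Cherlin [Ch] and Cherlin–Shelah [CS]. So are supersimple ones, by Pillay–Scanlon–Wagner [PSW]. Hempel and Palacín [HP] proved that superrosy division rings and division rings of finite burden are centrally finite. They also proved commutativity for simple theories with a generic type of weight one. In o-minimal structures, the only noncommutative examples are the quaternions over real closed fields [PS, HP].

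Without a rank hypothesis, the known results concern positive characteristic. There, central finiteness was proved for stable and simple theories in [Mi1], for rosy theories in [HP], and for NIP and NTP₂ theories in [Mi2]. Conant, Freitag, Terry and Ye [CFTY] recently proved that infinite stable fields of positive characteristic are separably closed. Together with [Mi1], this gives commutativity in positive characteristic.

In characteristic zero, a stable field is known to be algebraically closed under further hypotheses: for example, if it is large [JTWY], strongly stable [JY], or an ultraproduct of fields of positive characteristic [CFTY]. To my knowledge, both parts of the question were open in characteristic zero.

### New results

**Theorem A.** *Every stable division ring is commutative.*

A finite-dimensional algebra over a stable field is again stable. Standard Galois cohomology [Se1, I.3.4 and II.3.1] therefore gives the following.

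**Corollary.** *Every stable field $K$ has trivial Brauer group. The norm map of every finite Galois extension of $K$ is surjective, and the absolute Galois group of $K$ is projective.*

Central finiteness holds for all rosy theories, a class that includes the stable, simple and o-minimal theories.

**Theorem B.** *Every rosy division ring is centrally finite.*

This removes the rank hypothesis from the main theorem of [HP]. When the rank is present, we obtain a much stronger conclusion.

**Theorem C.** *A superrosy division ring is either commutative or a quaternion algebra $(-1,a)_K$ over a formally real field $K$.*

Hamilton's quaternions show that the second case occurs. We do not settle the stable fields conjecture in characteristic zero, or commutativity for arbitrary simple theories.

### Method

For Theorem B we follow [HP] in studying solutions of $bx-xb=1$ and logarithmic derivatives on $Z(C(x))$. The new point is that the chain condition forces this differential field to contain a "Gaussian" $e^{x^2/2}$. Conjugations by two Gaussians generate an action of $\mathrm{SL}_2(\mathbb Z)$, and so $b$ is conjugate to $-b$.

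For Theorem A we use the fact that no single formula distinguishes generic $\ell^n$-th powers for different large $n$. We combine this with the Steinberg relation, and with a cyclotomic identity that plays a role like that of Frobenius in [CFTY].

**Conventions.** Rings may carry extra structure. "Definable" allows parameters and imaginaries. The conclusions of Theorems A–C are preserved under elementary equivalence, so we work in a monster model unless stated otherwise.

## 2. Preliminaries

We use the chain condition of [HP, §3] in the following form.

**Lemma 2.1.** *Let $G$ be an abelian group definable in a rosy theory. Let $\mathcal H$ be a nonempty set of subgroups defined by instances of one formula.*

1. *There is $d$ such that no $H_0,\dots,H_d\in\mathcal H$ satisfy $[H_0\cap\dots\cap H_{i-1}:H_0\cap\dots\cap H_i]\ge d$ for all $1\le i\le d$.*
2. *There are a finite intersection $J$ of members of $\mathcal H$ and an integer $e\ge1$ such that $eJ\subseteq H$ for all $H\in\mathcal H$.*

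*Proof.* If (1) fails, compactness gives an infinite sequence of uniformly definable subgroups for which all the successive indices are infinite. Consider the equivalence rank attached to the coset relations of this formula. This rank is finite in a rosy theory [EO, §5], and it is translation invariant. It therefore drops at every step of the chain, which is impossible.

For (2), take a chain of maximal length with all indices at least $d$, and let $J$ be its last term. Then $[J:J\cap H]<d$ for all $H\in\mathcal H$. Take $e=d!$. ∎

We also need standard facts on Brauer groups [GS, Chapters 2 and 4]. For a cyclic extension $E/F$, the kernel $\operatorname{Br}(E/F)$ of $\operatorname{Br}(F)\to\operatorname{Br}(E)$ is isomorphic to $F^\times/N_{E/F}(E^\times)$.

If $\zeta\in F$ is a primitive $n$-th root of unity, the *symbol* $(a,b)_\zeta\in\operatorname{Br}(F)$ is the class of the algebra with relations $i^n=a$, $j^n=b$, $ij=\zeta ji$. The symbol is bimultiplicative, antisymmetric and killed by $n$. It satisfies
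$$(1-a,a)_\zeta=0,\qquad (a,a)_\zeta=(a,-1)_\zeta,\qquad d\,(a,b)_\zeta=(a,b)_{\zeta^d}\quad\text{for } d\mid n.$$
If $E/F$ is cyclic of degree $n$, every element of $\operatorname{Br}(E/F)$ is then a symbol. The relation $(a,b)_\zeta=0$ is definable in $F$, since it says that an algebra of dimension $n^2$ is a matrix algebra.

**Lemma 2.2.** *If $\operatorname{Br}(K)\ne0$, there are a finite separable extension $K'/K$ and a cyclic extension $E/K'$ of prime degree $\ell$ with $\operatorname{Br}(E/K')\neq0$. If $\ell\ne\operatorname{char}K$, we can also require $\mu_\ell\subseteq K'$.*

*Proof.* Take a class $\alpha$ of prime order $\ell$ and a finite Galois splitting field $L$, containing $\mu_\ell$ if $\ell\neq\operatorname{char}K$. Let $F$ be the fixed field of a Sylow $\ell$-subgroup of $\operatorname{Gal}(L/K)$. Then $\alpha$ is nonzero over $F$, and $\mu_\ell\subseteq F$ if $\ell\ne\operatorname{char}K$. The extension $L/F$ is a tower of cyclic extensions of degree $\ell$. Take the step at which $\alpha$ becomes zero. ∎

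## 3. Rosy division rings are centrally finite

Let $D$ be a rosy division ring with centre $k$. Write $C(X)$ for the centralizer of $X$, and put $\delta_a(x)=ax-xa$.

**Lemma 3.1.** *Centralizers in $D$ are definable and satisfy both chain conditions.*

*Proof.* An infinite descending chain would give elements $a_i$ with $C(a_0)\supsetneq C(a_0,a_1)\supsetneq\cdots$. These are infinite division rings, so each has infinite additive index in the previous one. This contradicts Lemma 2.1. In particular, every centralizer is the centralizer of a finite set. The ascending chain condition follows because $C$ is an order-reversing involution on centralizers. ∎

For stable and simple theories, the next lemma is due to Milliet [Mi2], who adapted an argument of Scanlon. We give a direct proof.

**Lemma 3.2.** *If $a$ is transcendental over $k$, then $\delta_a$ is surjective.*

*Proof.* Suppose $H=\delta_a(D)$ is proper. It is a right vector space over the infinite field $k(a)$, so it has infinite index.

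Let $t$ be a central indeterminate. Make $D$ a left $D[t]$-module by
$$\Big(\sum t^ic_i\Big)\cdot x=\sum c_ixa^i.$$
If $b=uau^{-1}$, then $(t-b)\cdot D=uH$.

Suppose that $J$ is a finite intersection of groups $uH$, and that $f\cdot D\subseteq J$ for some nonzero $f=\sum t^ic_i$. Initially take $J=D$ and $f=1$. For $b=uau^{-1}$, division gives
$$f=(t-b)g+r,\qquad r=\sum b^ic_i=u\sum a^iu^{-1}c_i.$$
The ring $D\otimes_kD^{\mathrm{op}}$ is simple [La, 15.1], so it acts faithfully on $D$. Its element $\sum a^i\otimes c_i$ is nonzero because $a$ is transcendental. Hence we can choose $u$ with $r\ne0$.

Then $D=rD\subseteq J+uH$, so $[J:J\cap uH]=[D:uH]$ is infinite. Moreover, the nonzero polynomial
$$f'=f\,(t-r^{-1}br)=(t-b)\big(g\,(t-r^{-1}br)+r\big)$$
satisfies $f'\cdot D\subseteq J\cap uH$. The construction therefore continues forever, contradicting Lemma 2.1. ∎

**Lemma 3.3.** *Let $(F,\partial)$ be a differential field of characteristic zero definable in a rosy theory, and suppose $\partial x=1$. Then every element of $\mathbb Q(x)$ has the form $\partial y/y$ with $y\in F^\times$.*

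*Proof.* The element $x$ is transcendental over $\mathbb Q$, since $\partial x\neq0$. The set $B=\{\partial y/y:y\in F^\times\}$ is a definable additive subgroup, and it contains $1/(x-j)$ for every integer $j$. By Lemma 2.1(2), there are $g_1,\dots,g_n\in\mathbb Q(x)^\times$ and $e\geq1$ such that
$$e\bigcap_{i\le n}g_i^{-1}B\subseteq g^{-1}B\qquad\text{for all }g\in\mathbb Q(x)^\times.\tag{1}$$

Choose a nonzero $P\in\mathbb Q[x]$ such that every $Pg_i$ is a polynomial, and choose $m$ larger than all their degrees. Put
$$f=\frac{P}{(x-1)\cdots(x-m)}.$$
By partial fractions, each $g_if$ is a rational linear combination of the elements $1/(x-j)$. After multiplying $f$ by a positive integer, all these coefficients are integers. Then $g_if\in B$ for all $i$.

By (1), $egf\in B$ for every $g\in\mathbb Q(x)^\times$. Thus $\mathbb Q(x)\subseteq B$. ∎

**Lemma 3.4.** *Put $\ell=\operatorname{char}D$ if this is positive, and $\ell=2$ otherwise. If $b$ is transcendental over $k$, then $C(b)\subsetneq C(b^\ell)$.*

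*Proof.* By Lemma 3.2, choose $x$ with $bx-xb=1$. In positive characteristic, $\delta_{b^\ell}(x)=\delta_b^\ell(x)=0$, and we are done.

Assume the characteristic is zero. Applying $\delta_b$ to an equation $xy=yx$ shows that $\delta_b$ preserves $C(x)$. Being a derivation, it also preserves the definable field $Z(C(x))$. Lemma 3.3 gives a nonzero $y\in Z(C(x))$ with $by-yb=yx$. The inner automorphism $\alpha(w)=y^{-1}wy$ satisfies
$$\alpha(b)=b+x,\qquad\alpha(x)=x.$$

Likewise, $-\delta_x$ preserves $Z(C(b))$ and sends $b$ to $1$. So there is a nonzero $z\in Z(C(b))$ with $zx-xz=zb$. The inner automorphism $\beta(w)=z^{-1}wz$ satisfies
$$\beta(b)=b,\qquad\beta(x)=x-b.$$

Under $\alpha\circ\beta$ we have
$$b\longmapsto b+x\longmapsto x\longmapsto -b.$$
Hence some element conjugates $b$ to $-b$. It commutes with $b^2$ but not with $b$. ∎

**Proof of Theorem B.** Suppose $D$ is not centrally finite. By Lemma 3.1, we may replace $D$ by a centralizer that is minimal among those that are not centrally finite. Choose a noncentral $a\in D$. Then $C(a)$ is centrally finite.

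If $a$ were algebraic over $k$, then $D$ would have finite dimension over $C(a)$ [La, 15.4], and hence over the field $Z(C(a))$. But a division ring of finite dimension over a subfield is centrally finite [La, 15.8]. So $a$ is transcendental. Lemma 3.4 now gives
$$C(a)\subsetneq C(a^\ell)\subsetneq C(a^{\ell^2})\subsetneq\cdots,$$
contradicting Lemma 3.1. ∎

## 4. The Brauer group of a stable field

Let $K$ be an infinite field definable in a stable theory, over a small model $M$. Fix a prime $\ell\neq\operatorname{char}K$. For a global type $\mathfrak p$, the notation $x\models\mathfrak p|A$ means that $x$ realizes its restriction to $M\cup A$. Unless stated otherwise, "generic" means generic over all parameters in use.

We use the following standard facts; see [Po, Chapters 1 and 5] and [Pi, Chapter 1].

* **(S1)** The groups $K^+$ and $K^\times$ are connected and have the same unique generic type. This type is invariant under invertible affine maps. A definable subgroup of $K^\times$ containing a generic element is all of $K^\times$.
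* **(S2)** For each formula $\varphi$, the $\varphi$-definitions of all global types are instances of a single formula.
* **(S3)** Any intersection of uniformly definable subgroups is a finite subintersection.
* **(S4)** If $\mathfrak p,\mathfrak q$ are $M$-definable global types, $x\models\mathfrak p|A$ and $y\models\mathfrak q|Ax$, then $x\models\mathfrak p|Ay$.
* **(S5)** The space of global $\varphi$-types has finite Cantor–Bendixson rank. Among the global extensions of a $\varphi$-type over $M$, the $M$-definable one is the unique one of maximal rank.

### 4.1. Two lemmas on generic elements

Put $G_n=K^{\times\ell^n}$ and $G_\infty=\bigcap_n G_n$. Let $\mathfrak p_n$ be the global type of $w^{\ell^n}$ for generic $w$. It is $M$-definable and invariant under multiplication by $G_n$.

**Lemma 4.1.** *For every formula $\varphi(x,y)$, the $\varphi$-part of $\mathfrak p_n$ is independent of $n$ for large $n$.*

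*Proof.* Let $S_n$ be the group of those $g\in K^\times$ such that, for all $a\in K^\times$ and all $b$,
$$\varphi(agx,b)\in\mathfrak p_n\iff\varphi(ax,b)\in\mathfrak p_n.$$
These groups are uniformly definable by (S2), and $G_n\subseteq S_n$. By (S3), there is $j$ with $\bigcap_nS_n=\bigcap_{n\le j}S_n$. Thus $G_j\subseteq S_n$ for all $n$.

Fix $n\ge j$ and $b$. Take $u\models\mathfrak p_j|b$ and $v\models\mathfrak p_n|bu$. Then $u\in S_n$ and $v\in S_j$. Using (S4), we get
$$\varphi(v,b)\iff\varphi(uv,b)\iff\varphi(u,b).\qquad∎$$

The $\mathfrak p_n$ therefore converge to a global type $\mathfrak p_\infty$. It is $M$-definable and nonalgebraic, concentrates on $G_\infty$, and is invariant under multiplication by $G_\infty$.

**Lemma 4.2.** *Let $N$ be a proper definable subgroup of $K^\times$ containing $K^{\times\ell}$. Let*
$$f(X)=c\prod_{i=1}^r(X-a_i)^{n_i},$$
*where $c\in K^\times$, the $a_i\in K$ are distinct, $n_i\in\mathbb Z$, and $\ell\nmid n_1$. Then $f(w)\notin N$ for generic $w$.*

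*Proof.* Let $\chi:K^\times\to K^\times/N$ be the quotient map. We write the target additively, as an $\mathbb F_\ell$-vector space. Suppose the conclusion fails. For independent generics $w,t$, the element $w/t$ is generic, so
$$\chi(c)-\Big(\sum_i n_i\Big)\chi(t)+\sum_i n_i\chi(w-a_it)=0.\tag{2}$$

Fix $s\in K$. The generic type of $K^2$ is translation invariant, so we may apply to (2) the difference operators along the $r$ vectors
$$(s,0),\qquad \frac{s}{a_i-a_1}(a_i,1)\quad(2\le i\le r).$$
The first kills the terms $\chi(c)$ and $\chi(t)$. The $i$-th kills $\chi(w-a_it)$. Each vector increases $w-a_1t$ by $s$. Writing $\tau_s$ for translation by $s$, we conclude that $(\tau_s-1)^r\chi$ vanishes at elements generic over $s$.

Modulo $\ell$, we have $(\tau_s-1)^{\ell^r}=\tau_{\ell^rs}-1$. Since $\ell$ is invertible in $K$, it follows that $\chi(w+s)=\chi(w)$ for every $s$ and every $w$ generic over $s$. For independent generics $w,s$, this gives
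$$\chi(w)=\chi(w+s)=\chi(s).$$
So the generic element $w/s$ lies in $N$, contradicting (S1). ∎

### 4.2. Cyclotomic norms

**Proposition 4.3.** *Suppose that the roots of unity of $\ell$-power order in $K$ form a finite group $\mu_m$, with $m\geq\ell$. Then the norm map from $L=K(\mu_{\ell m})$ to $K$ is surjective.*

*Proof.* The extension $L/K$ is cyclic of degree $\ell$. Its norm group $N$ is definable and contains $K^{\times\ell}$. Suppose $N\ne K^\times$. Put $G=K^{\times m}$, and define
$$h(y)=(1-y)N\qquad\text{for }y\in G\setminus\{1\}.$$

We have the identity
$$1-w^{\ell m}=(1-w^m)\prod_{\eta}(1-\eta w^\ell),$$
where $\eta$ runs over the generators of $\mu_m$. Each factor $1-\eta w^\ell$ is the norm of the nonzero element $1-\eta^{1/\ell}w\in L$. Hence, for $y\in G\setminus\{1\}$, we have $y^\ell\neq1$ and
$$h(y^\ell)=h(y).\tag{3}$$

Let $q,q'$ range over the powers of $\ell$, including $1$. For $x,y\in G$, take $w$ generic over $x,y$, put $z=w^m$, and define
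$$E_q(x,y)\iff h(z^qx)=h(z^qy).$$
These relations have three properties.

* $E_1$ is equality. Indeed, if $x\neq y$, then $(1-xX^m)/(1-yX^m)$ has $m$ simple zeros and $m$ simple poles, all in $K$. So Lemma 4.2 applies.
* By (3), $E_q(x,y)$ is equivalent to $E_{qq'}(x^{q'},y^{q'})$.
* By Lemma 4.1, there is a power $q_0$ of $\ell$ with $E_{qq_0}=E_{q_0}$ for all $q$.

Consequently, for every $q$,
$$E_q(x,y)\iff E_{qq_0}(x^{q_0},y^{q_0})\iff E_{q_0}(x^{q_0},y^{q_0})\iff E_1(x,y)\iff x=y.$$
Using (3) again, we obtain for $x,y\in G$
$$y=x^q\iff E_q(x^q,y)\iff h(zx)=h(z^qy).$$

The last condition is the definition of the global type of $(z,z^q)$ for one fixed formula. By (S2), the maps $x\mapsto x^q$ on $G$ are uniformly definable. So are their images.

By (S3), $G_n=G_{n+1}$ for some $n$. This implies $K^\times=\mu_mK^{\times\ell}$. Hence $N$ has finite index, contradicting the connectedness of $K^\times$. ∎

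### 4.3. Vanishing of symbols

**Proposition 4.4.** *If $\mu_\ell\subseteq K$, then every symbol of degree $\ell$ over $K$ is zero.*

*Proof.* For $n\ge1$ put $K_n=K(\mu_{\ell^n})$, and let $K_\infty=\bigcup_n K_n$. Each $K_n$ is definable over $M$. Either $K_{n+1}=K_n$, or Proposition 4.3 applies to $K_{n+1}/K_n$. In both cases $\operatorname{Br}(K_{n+1}/K_n)=0$. Thus every map
$$\operatorname{Br}(K_n)\longrightarrow\operatorname{Br}(K_\infty)\tag{4}$$
is injective.

Choose primitive $\ell^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^\ell=\zeta_n$. For $a,b\in K^\times$, write $(a,b)_n$ for $(a,b)_{\zeta_n}\in\operatorname{Br}(K_\infty)$. Then
$$\ell^j(a,b)_{n+j}=(a,b)_n.$$
By (4), the relation $(a,b)_n=0$ can be tested over $K_n$, so it is $M$-definable. Put
$$R_n=\{a\in K^\times:(a,b)_n=0\text{ for all }b\in K^\times\},\qquad R_\infty=\bigcap_nR_n.$$
The group $R_\infty$ contains $G_\infty$. It also contains $-1$, which is an $\ell^n$-th power in $K_\infty$ for every $n$. By (4), it suffices to prove $R_1=K^\times$.

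**Step 1.** *If $c\in R_\infty$, $w\in K^\times$, $q=\ell^j$ and $cw^q\neq1$, then $(1-cw^q,w)_n=0$ for all $n$.*

Put $z=1-cw^q$. The Steinberg relation gives
$$0=(z,cw^q)_{n+j}=(z,c)_{n+j}+q\,(z,w)_{n+j}=(z,w)_n.$$

**Step 2.** *If $c\in R_\infty$ and $y\models\mathfrak p_\infty|c$, then $c+y\in R_\infty$.*

Fix $n$, and let $\psi(x;a,u)$ say that $ax\ne1$ and $(1-ax,u)_n=0$. By Lemma 4.1, choose $j$ such that all $\mathfrak p_i$ with $i\geq j$ have the same $\psi$-part. Put $q=\ell^j$.

Let $u\in K^\times$ be arbitrary, and let $v$ be generic over $c,u$. Apply Step 1 to $w=uv^{\ell^n}$. Since $\ell^n$ kills the symbol, we get
$$(1-cu^qv^{q\ell^n},\,u)_n=0.$$
Thus $\psi(x;cu^q,u)$ belongs to $\mathfrak p_{j+n}$, and hence to $\mathfrak p_j$. The type $\mathfrak p_j$ is invariant under multiplication by $u^q$. Therefore $\psi(x;c,u)$ belongs to $\mathfrak p_j$, and hence to $\mathfrak p_\infty$. This holds for every $u\in K^\times$.

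Now take $u$ generic over $c,y$. By (S4), $y\models\mathfrak p_\infty|cu$, so $(1-cy,u)_n=0$. The definable subgroup $\{b:(1-cy,b)_n=0\}$ thus contains a generic element. By (S1), $1-cy\in R_n$.

Since $n$ was arbitrary, $1-cy\in R_\infty$. Applying this to $-1/c$ in place of $c$ gives $c+y=c(1+y/c)\in R_\infty$.

**Step 3.** *Sums of realizations of $\mathfrak p_\infty$ have a nonzero additive stabilizer.*

For $k\ge1$, let $\mathfrak q_k$ be the global type of a sum of $k$ independent realizations of $\mathfrak p_\infty$. It is $M$-definable and invariant under multiplication by $G_\infty$. By Step 2 and induction, it concentrates on $R_\infty$.

Let $\varphi(x;a,b)$ be the formula $ax+b\in R_1$, and let $\mathfrak r_k$ be the $\varphi$-part of $\mathfrak q_k$. Invertible affine maps permute the instances of $\varphi$. They therefore act by homeomorphisms on the space of global $\varphi$-types.

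For $y\models\mathfrak p_\infty|M$, the translate $\mathfrak r_k+y$ has the same restriction to $M$ as $\mathfrak r_{k+1}$. By (S5),
$$\operatorname{CB}(\mathfrak r_k)=\operatorname{CB}(\mathfrak r_k+y)\le\operatorname{CB}(\mathfrak r_{k+1}),$$
and equality forces $\mathfrak r_k+y=\mathfrak r_{k+1}$. The ranks are bounded, so we can fix $k$ for which equality holds.

The definable additive group
$$S=\{s\in K:\mathfrak r_k+s=\mathfrak r_k\}$$
then contains $y-y'$ for any $y,y'\models\mathfrak p_\infty|M$. Hence $S\neq0$. Since $\mathfrak r_k$ is invariant under multiplication by $G_\infty$, so is $S$.

**Step 4.** *$R_1=K^\times$.*

The definable ring $A=\{a\in K:aS\subseteq S\}$ contains $G_\infty$. By compactness, it contains all $q$-th powers for some power $q$ of $\ell$. So $A$ is infinite. It is a field, because $a^{-1}=a^{q-1}(a^{-1})^q$.

For $x\in K$, the polynomial $(T+x)^q$ takes values in $A$ at all $T\in A$. By interpolation, its coefficients lie in $A$. In particular $qx\in A$. Since $q\ne0$ in $K$, we get $A=K$, and therefore $S=K$.

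Finally, take $s$ generic over $M$ and $x\models\mathfrak q_k|s$. We have $x\in R_1$ and $s\in S$, so $x+s\in R_1$. By (S4), $x+s$ is generic over $M$. Hence $R_1=K^\times$. ∎

**Proof of Theorem A.** By Theorem B, a stable division ring has finite dimension over its centre $K$. It suffices to show that $\operatorname{Br}(K)=0$. For finite $K$ this is Wedderburn's theorem.

Suppose $K$ is infinite and $\operatorname{Br}(K)\neq0$. Take $E/K'$ and $\ell$ as in Lemma 2.2. The field $K'$ is infinite and stable. By Scanlon's theorem it has no Artin–Schreier extension (see [KSW, Theorem 4.3]), so $\ell\ne\operatorname{char}K$. Then $\operatorname{Br}(E/K')$ consists of symbols of degree $\ell$. These vanish by Proposition 4.4, a contradiction. ∎

## 5. Superrosy division rings

The next proposition assumes no model-theoretic tameness. Its use of Ramsey theory for multiplicative subgroups of finite index goes back to Bergelson–Shapiro [BS] and Turnwald [Tu].

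**Proposition 5.1.** *Let $K$ be an infinite field and $\ell\ne\operatorname{char}K$ a prime. Suppose that $\mu_\ell\subseteq K$, that $-1\in K^{\times\ell}$, and that $K^\times/K^{\times\ell}$ is finite. If some symbol of degree $\ell$ is nonzero, then an elementary extension of $K$ has a definable additive subgroup $H$ and an element $\delta\ne0$ with $\delta H\subsetneq H$.*

*In particular, $K$ has the strict order property and is not rosy.*

*Proof.* Let $F\succ K$ be $|K|^+$-saturated. Write $(a,b)$ for the symbol of degree $\ell$ over $F$. Its radical
$$R=\{a\in F^\times:(a,b)=0\text{ for all }b\in F^\times\}$$
is $K$-definable and contains $F^{\times\ell}$. Let $\chi:F^\times\to V=F^\times/R$ be the quotient map. The group $V$ is finite and nontrivial, $\chi(K^\times)=V$, and $-1\in R$.

**A comparison principle.** Suppose that
$$w=x_i+y_i,\qquad w'=x_i'+y_i'$$
for each $i$ in some index set, with all summands nonzero. Suppose that $\chi(x_i)=\chi(x_i')$ and $\chi(y_i)=\chi(y_i')$, and that the elements $\chi(y_i/x_i)$ generate $V$. We claim that
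$$w,w'\neq0\quad\text{and}\quad\chi(w)=\chi(w').\tag{5}$$

If $w$ or $w'$ were zero, every $\chi(y_i/x_i)$ would be trivial, which is impossible. Now expand the Steinberg relation $(x_i/w,y_i/w)=0$, using $(w,w)=(w,-1)=0$. This gives
$$(w,y_i/x_i)=(x_i,y_i).$$
The same holds for the primed elements. Subtracting gives $(w/w',y_i/x_i)=0$ for all $i$. Hence $w/w'\in R$, proving (5).

**Infinitesimals.** Put
$$I=\{\varepsilon\in F:1+a\varepsilon\in R\text{ for all }a\in K\}.$$
This set is closed under multiplication by $K$, and $I\cap K=\{0\}$. For $c\in K^\times$ and $\varepsilon\in I$, we have $\chi(c+\varepsilon)=\chi(c)$.

We show that $I\ne\{0\}$. Let $A\subseteq K$ be finite, with $0,1\in A$. For large $n$, choose $t_1,\dots,t_n\in K$ with all nonempty subsums nonzero. Colour $\alpha\in A^n$ by $\chi(\sum\alpha_jt_j)$, using an extra colour when the sum is zero.

The Hales–Jewett theorem gives $x\in K$ and $s\in K^\times$ such that all the elements $x+as$, for $a\in A$, have the same colour. This cannot be the extra colour. So $x\neq0$, and $1+as/x\in R$ for all $a\in A$. Saturation now gives a nonzero $\varepsilon\in I$.

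**A finite configuration.** As $a$ runs over $K^\times$, the element $1+a\varepsilon$ stays in $R$, while $\chi(a\varepsilon)$ takes every value in $V$. By elementarity, there are $r_1,\dots,r_d\in(R\cap K)\setminus\{1\}$ such that the classes $\chi(r_i-1)$ exhaust $V$.

Let $C$ consist of all products $a\prod_i r_i^{e_i}$, where $e_i\in\{0,1\}$ and $a$ runs over a set of representatives for $V$ in $K^\times$. Then:

* (i) $\chi(C)=V$.
* (ii) For each $c_0\in C$, the classes $\chi((c_0-c)/c)$, for $c\in C\setminus\{c_0\}$, exhaust $V$.

For (ii), note that for each $i$ one of $c_0r_i^{\pm1}$ lies in $C$, and that $\chi(r_i^{-1}-1)=\chi(r_i-1)$.

**The subgroup.** Consider the $K$-definable set
$$X=\{y\in F: y+c\neq0\text{ and }\chi(y+c)=\chi(c)\text{ for all }c\in C\}.$$
It contains $0$.

First, $X+I\subseteq X$. For $y\in X$, $\varepsilon\in I$ and $c_0\in C$, compare
$$y+\varepsilon+c_0=(y+c)+(c_0-c+\varepsilon),\qquad c_0=c+(c_0-c),$$
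as $c$ runs over $C\setminus\{c_0\}$. By (ii) and (5), $\chi(y+\varepsilon+c_0)=\chi(c_0)$.

Second, $\delta X\subseteq I$ for every nonzero $\delta\in I$. Put $\eta=1/\delta$, so that $\chi(\eta-c)=\chi(\eta)$ for $c\in C$. For $y\in X$, compare
$$\eta+y=(\eta-c)+(y+c),\qquad \eta=(\eta-c)+c,$$
as $c$ runs over $C$. By (i) and (5), $1+\delta y\in R$. Replacing $\delta$ by its $K^\times$-multiples gives $\delta y\in I$.

Let $H=\{h\in F:h+X=X\}$. This is a $K$-definable additive subgroup with $I\subseteq H\subseteq X$. Being nonzero, it contains a nonzero element of $K$, so $H\ne I$. For any nonzero $\delta\in I$, we obtain
$$\delta H\subseteq I\subsetneq H.$$

The groups $\delta^nH$ form a uniformly definable, strictly descending chain. Taking every $e$-th term makes all indices at least $2^e$. By Lemma 2.1, $K$ is not rosy. ∎

**Proof of Theorem C.** Let $D$ be a noncommutative superrosy division ring with centre $K$. It is centrally finite by Theorem B, so $K$ is infinite by Wedderburn's theorem.

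Every finite extension $L$ of $K$ is superrosy. Hence all the groups $L^\times/L^{\times n}$ are finite, and $L$ is perfect [Kr, Fact 1.9 and §2].

We claim that $\operatorname{Br}(L)=0$ whenever $\sqrt{-1}\in L$. Otherwise, apply Lemma 2.2 to $L$, obtaining $E/K'$ of degree $\ell$. If $\ell=\operatorname{char}K$, every element of the perfect field $K'$ is an $\ell$-th power, and hence a norm from $E$. If $\ell\neq\operatorname{char}K$, Proposition 5.1 shows that all symbols of degree $\ell$ over $K'$ vanish. Either way $\operatorname{Br}(E/K')=0$, a contradiction.

Thus $K(\sqrt{-1})$ splits $D$. It must be a quadratic extension, and $D\cong(-1,a)_K$ for some $a\in K^\times$.

The claim also gives $\operatorname{cd}_2K(\sqrt{-1})\le1$. If $K$ were not formally real, its absolute Galois group would be torsion-free, by the Artin–Schreier theorem. A torsion-free profinite group has the same cohomological $2$-dimension as its open subgroups [Se2]. We would then have $\operatorname{Br}(K)[2]=H^2(K,\mu_2)=0$, contradicting the existence of $D$. So $K$ is formally real. ∎
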